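# Existence of Gibbs measures for two-dimensional interfaces in an i.i.d. environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the harmonic interface over $\mathbb Z^d$, $d\ge2$, in an environment of general i.i.d. weights on a random substrate almost surely has uncountably many extreme Gibbs measures. This holds at every positive temperature at which the Boltzmann weights have finite mean, and for both real and lattice heights. In dimension two the real-valued model without disorder has no Gibbs measure at all. The measures we construct are asymptotically planar, with tilts that depend on the environment and form a set of positive Hausdorff dimension. Thus the non-existence of bi-infinite geodesics and polymers does not extend from paths to surfaces. The proof is a second moment argument over tilts, modeled on the Kakeya problem for planes.

## 1. Introduction

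This paper concerns an elastic interface in a random environment, described by a height function over $\mathbb Z^d$. For $d=1$ the interface is a directed polymer, and at zero temperature it is a geodesic of a last-passage percolation model. We ask whether an infinite interface can be in equilibrium with a typical environment.

For paths this is the question about bi-infinite geodesics that Kesten [18] attributes to Furstenberg, and the answers obtained so far are negative. Non-trivial bi-infinite geodesics were ruled out for exponential weights by Basu, Hoffman, and Sly [3] and by Balázs, Busani, and Seppäläinen [2], and for geometric weights by Groathouse, Janjigian, and Rassoul-Agha [16]. Busani and Seppäläinen [7] treated the inverse-gamma polymer. A recent manuscript of OpenAI [22] covers planar first-passage percolation with atomless weights under a moment condition, and a last-passage version is announced in [17].

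The known results for two-dimensional interfaces point the same way. Without disorder, the real-valued model has no Gibbs measure when $d\le2$ [12]. Bovier and Külske [6] showed that a disordered solid-on-solid model has no translation-covariant Gibbs state when $d\le2$. Dembin, Elboim, Hadas, and Peled [11] proved that the ground state of the harmonic model with flat boundary values delocalizes when $d\le4$. The existence results we know of require either $d\ge5$ [11], or $d\ge3$ and weak disorder [4, 5].

These negative results leave room for boundary conditions chosen after the environment is revealed. Newman's heuristic against bi-infinite geodesics [1, Section 4.5.1] indicates what to expect from such a choice. Suppose the interface fluctuates by $\ell^\xi$ over distance $\ell$. With a given tilt it passes near a given point with probability about $\ell^{-\xi}$, and about $\ell^{d(1-\xi)}$ tilts can be told apart at this scale. Some tilt should therefore succeed when $\xi<d/(d+1)$. This fails for paths, where $\xi=2/3$. It holds for $d=2$, where $\xi\le1/2$.

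The same contrast appears in geometric measure theory. A null set in $\mathbb R^2$ can contain a line in every direction, but a null set in $\mathbb R^3$ cannot contain a translate of every plane [13, 20].

Our main result, Theorem 2.1, confirms the prediction of this count at positive temperature. We know of no earlier construction of a Gibbs measure for an interface over $\mathbb Z^2$ in an environment of this kind. The argument needs two estimates, recorded as Assumptions 4.1 and 5.1. The first bounds the roughness of the interface. The second says that thermal noise does not spread the interface out. Both are proved for general i.i.d. weights in the appendixes, so Theorem 2.1 is unconditional.

The result falls short of the corresponding question for the nearest-neighbor disordered Ising ferromagnet on $\mathbb Z^3$. Our proof uses an exact shear invariance that the Ising model lacks.

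## 2. Setting and the main result

Fix $d\ge2$ and an inverse temperature $\beta\in(0,\infty)$. Throughout, the *weights* $\{\omega_{x,k}:x\in\mathbb Z^d,k\in\mathbb Z\}$ are i.i.d. and satisfy

$$\operatorname{Var}(\omega_{0,0})>0,\qquad \mathbb E[e^{\beta\omega_{0,0}}]<\infty,\qquad \mathbb E[|\omega_{0,0}|^p]<\infty\quad\text{for all }p\ge1. \tag{2.1}$$

Atoms are allowed. Non-constant bounded weights and Gaussian weights satisfy (2.1) for every $\beta$.

The *substrate* $\{U_x:x\in\mathbb Z^d\}$ consists of i.i.d. uniform variables on $[0,1)$, independent of the weights. The weight $\omega_{x,k}$ is collected when the height at $x$ lies in the *cell* $[U_x+k,U_x+k+1)$. Let $m$ be either Lebesgue measure on $[0,1)$ (real heights) or the point mass at $0$ (lattice heights). Define measures on $\mathbb R$ by

$$M_x(A)=\sum_{k\in\mathbb Z}e^{\beta\omega_{x,k}}\,m(A-U_x-k). \tag{2.2}$$

We call $M=(M_x)_{x\in\mathbb Z^d}$ the *environment*. It has the following property:

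$$\text{the } M_x \text{ are i.i.d., non-zero, of finite intensity, and invariant in law under translations of }\mathbb R. \tag{2.3}$$

For a finite $\Delta\subset\mathbb Z^d$ and $\tau\in\mathbb R^{\mathbb Z^d}$, let $\gamma_\Delta^\tau$ be the probability measure under which $\varphi=\tau$ off $\Delta$ and $\varphi_\Delta$ has distribution

$$\frac1{Z_\Delta^\tau}\exp\Bigl\{-\frac\beta2\sum_{\substack{\{x,y\}\cap\Delta\ne\varnothing\\ x\sim y}}(\varphi_x-\varphi_y)^2\Bigr\}\prod_{x\in\Delta}M_x(d\varphi_x).$$

Almost surely $\int e^{-ct^2}M_x(dt)<\infty$ for all $x$ and all $c>0$. On this event all these measures are well defined, and by dominated convergence they depend weakly continuously on $\tau$.

A *Gibbs measure* is a probability measure on $\mathbb R^{\mathbb Z^d}$ under which, for each finite $\Delta$, the conditional law of $\varphi$ given its values off $\Delta$ is $\gamma_\Delta^\varphi$. For $\theta\in\mathbb R^d$ and $\xi\in(0,1)$ let

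$$\Omega_{\theta,\xi}=\Bigl\{\varphi\in\mathbb R^{\mathbb Z^d}:\ \sup_{x}\frac{|\varphi_x-\theta\cdot x|}{(1+|x|)^\xi}<\infty\Bigr\}.$$

Let $\mathcal T_\xi$ be the random set of tilts $\theta$ for which some Gibbs measure is concentrated on $\Omega_{\theta,\xi}$. Set $\alpha_d=\max(1-d/4,0)$.

**Theorem 2.1.** *Let $d\ge2$ and assume (2.1). The following hold for both real and lattice heights.*

*(a) Let $\xi\in(\alpha_d,1)$. If $\Theta\subset\mathbb R^d$ is compact and $\dim\Theta>\xi/(1-\xi)$, then $\mathcal T_\xi\cap\Theta\neq\varnothing$ almost surely.*

*(b) Let $\alpha_d<\xi<d/(d+1)$. Almost surely, $\dim(\mathcal T_\xi\cap O)\ge d-\xi/(1-\xi)$ for every non-empty open $O\subset\mathbb R^d$.*

*(c) Almost surely there are uncountably many mutually singular extreme Gibbs measures.*

Letting $\xi\downarrow\alpha_d$ shows that the set of realized tilts has dimension at least $1$ when $d=2$, at least $8/3$ when $d=3$, and $d$ when $d\ge4$. We make three comments on the hypotheses and the conclusion.

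a) The disorder may be arbitrarily weak, but it cannot be removed. With constant weights and real heights the model is the Gaussian free field, which has no Gibbs measure when $d=2$. The condition $\operatorname{Var}(\omega_{0,0})>0$ is used only in Appendix B.

b) The substrate makes the law of the environment invariant under real vertical shifts. Together with the quadratic energy, this gives Lemma 3.1 and identity (A.3). We do not treat a flat substrate or other elastic energies.

c) For $d\le4$ we expect each fixed tilt to lie outside $\mathcal T_\xi$ almost surely. We do not prove this, and we do not claim that the dimension bounds are sharp.

**Organization of the paper.** Section 3 introduces tilted boundary conditions and shows how to pass to infinite volume. Section 4 states the roughness assumption and derives a uniform bound from it. Section 5 states the overlap assumption and proves Theorem 2.1. Apart from that final deduction, Sections 3–5 use only (2.3) and the two assumptions. Appendix A verifies Assumption 4.1 and Appendix B verifies Assumption 5.1.

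### 2.1. Notation

On $\mathbb R^d$, $|x|$ is the maximum norm and $\langle x\rangle=1+|x|$. Let $\Lambda_n=\{x\in\mathbb Z^d:|x|\le n\}$ and $B(x,n)=x+\Lambda_n$. The outer vertex boundary of $\Delta$ is $\partial\Delta$, and $\dim$ is Hausdorff dimension. For functions on $\mathbb Z^d$,

$$\mathcal D(f,g)=\sum_{x\sim y}(f_x-f_y)(g_x-g_y),\qquad \mathcal D(f)=\mathcal D(f,f),\qquad (Lf)_x=\sum_{y\sim x}(f_x-f_y),$$

where the first sum is over unordered edges. If $g$ has finite support, then $\mathcal D(f,g)=\sum_x g_x(Lf)_x$.

Positive finite constants $c$ and $C$ may change from line to line and never depend on $N$ or on lattice sites. Events involving $\mathcal T_\xi$ are projections of Borel sets, so they are analytic and measurable in the completed probability space.

## 3. Models with boundary

For $N\in\mathbb N$ let $V=\Lambda_{20N}$. Write $\mu^{\theta,a}$ for $\gamma_V^\tau$ with the affine boundary condition $\tau_x=a+\theta\cdot x$, and abbreviate $\mu=\mu^{0,0}$.

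Given the environment, $\psi$ and $\psi'$ denote two independent samples from $\mu$. We also use $\mathbb P$, $\mathbb E$, and $\|\cdot\|_p$ for the joint law of $(M,\psi,\psi')$.

For a deterministic $s\in\mathbb R^{\mathbb Z^d}$, define the sheared environment by $(T_sM)_x(A)=M_x(A+s_x)$. By (2.3), $T_sM$ has the same law as $M$. The next lemma is the familiar statistical tilt symmetry.

**Lemma 3.1.** *Let $\tau_x=b+\zeta\cdot x$. If $\varphi$ has law $\mu^{\theta,a}$ in the environment $M$, then $\varphi-\tau$ has law $\mu^{\theta-\zeta,a-b}$ in the environment $T_\tau M$.*

*Proof.* Since $L\tau=0$, subtracting $\tau$ changes the elastic energy by a quantity that depends only on the boundary values. The same substitution turns $M$ into $T_\tau M$. ∎

The following deterministic lemma shows that only a positive fraction of the mass needs to be kept from escaping.

**Lemma 3.2.** *Fix $K,\delta>0$, $\xi\in(0,1)$, and a compact $\Theta\subset\mathbb R^d$. Suppose there are $n_j\to\infty$, tilts $\theta_j\in\Theta$, and measures $\mu_j=\gamma_{V_j}^{\tau_j}$ with $V_j\supset\Lambda_{n_j}$, such that*

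$$\mu_j\bigl\{|\varphi_y-\theta_j\cdot y|\le K\langle y\rangle^\xi\ \text{ for all }y\in\Lambda_{n_j}\bigr\}\ge\delta .$$

*Then $\mathcal T_\xi\cap\Theta\ne\varnothing$.*

*Proof.* Pass to a subsequence along which $\theta_j\to\theta$ and $\mu_j$ converges weakly to some $\bar\mu$ on the compact space $[-\infty,\infty]^{\mathbb Z^d}$. For each $n$, the closed set

$$\{|\varphi_y-\theta\cdot y|\le(K+1)\langle y\rangle^\xi\text{ for all }y\in\Lambda_n\}$$

has $\mu_j$-measure at least $\delta$ for all large $j$. Hence $\bar\mu(\Omega_{\theta,\xi})\ge\delta$.

Fix a finite $\Delta$ and a continuous function $f$ of $\varphi_\Delta$. Let $g$ be a continuous function of $\varphi_{\Delta^c}$ that vanishes unless $\varphi_{\partial\Delta}$ lies in a fixed compact subset of $\mathbb R^{\partial\Delta}$. Then $\varphi\mapsto\gamma_\Delta^\varphi(f)g(\varphi)$ is continuous, so the identity $\mu_j(fg)=\mu_j(\gamma_\Delta^\varphi(f)g)$ passes to the limit. Thus, on the event that $\varphi_{\partial\Delta}$ is finite, the conditional law of $\varphi_\Delta$ under $\bar\mu$ given $\varphi_{\Delta^c}$ is that of $\gamma^\varphi_\Delta$.

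Let $\Omega'$ be the event that the supremum defining $\Omega_{\theta,\xi}$, taken over $x\notin\Delta$, is finite. This event depends only on $\varphi_{\Delta^c}$ and forces $\varphi_{\partial\Delta}$ to be finite. It therefore agrees with $\Omega_{\theta,\xi}$ up to a $\bar\mu$-null set, and conditioning on it leaves the conditional law of $\varphi_\Delta$ unchanged. So $\bar\mu(\,\cdot\mid\Omega_{\theta,\xi})$ is a Gibbs measure. ∎

## 4. Height fluctuation bounds

**Assumption 4.1.** *There is an $\alpha\in[0,1)$ with the following property. For all $\xi>\alpha$ and $p\ge1$ there is a $C$ such that, for all $N$ and all $x,y\in\Lambda_{2N}$,*

$$\|\psi_x-\psi_y\|_p\le C|x-y|^\xi\qquad\text{and}\qquad\|\psi_x\|_p\le CN^\xi .$$

By Theorem A.1, this holds for the environment (2.2) with $\alpha=\alpha_d$. We need it at all scales at once. For $x\in\Lambda_N$ set

$$R_x=\frac{|\psi_x|}{N^\xi}\ \vee\ \max_{y\in\Lambda_{2N}}\frac{|\psi_y-\psi_x|}{\langle y-x\rangle^\xi}.$$

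**Lemma 4.2.** *Suppose Assumption 4.1 holds and let $\xi\in(\alpha,1)$. Then $\mathbb E[R_x]\le C$ for all $N$ and all $x\in\Lambda_N$.*

*Proof.* Take $\xi'\in(\alpha,\xi)$ and $p>d/(\xi-\xi')$. Bounding the maximum by a sum gives

$$\mathbb E[R_x^p]\le C+C\sum_{y\in\mathbb Z^d}\langle y\rangle^{-p(\xi-\xi')}<\infty. \qquad ∎$$

## 5. Existence of Gibbs measures

Assumption 4.1 also holds without disorder, so it cannot imply existence by itself. The second input is that two samples in the same environment stay close at a positive fraction of sites.

**Assumption 5.1.** *There are $c_0>0$ and $L_0<\infty$ such that, for all large $N$,*

$$\frac1{|\Lambda_N|}\sum_{x\in\Lambda_N}\mathbb P\{|\psi_x-\psi_x'|\le L_0\}\ge c_0 .$$

By Theorem B.1, this holds for the environment (2.2). Theorem 2.1(a) is therefore a special case of the next result.

**Theorem 5.2.** *Suppose (2.3) and Assumptions 4.1 and 5.1 hold. Let $\xi\in(\alpha,1)$, and let $\Theta\subset\mathbb R^d$ be compact with $\dim\Theta>\xi/(1-\xi)$. Then $\mathcal T_\xi\cap\Theta\ne\varnothing$ almost surely.*

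We now set up the proof. Let $\kappa=\xi/(1-\xi)$. Frostman's lemma gives a probability measure $\nu$ on $\Theta$ with

$$\iint|\theta-\theta'|^{-\kappa}\,\nu(d\theta)\,\nu(d\theta')<\infty. \tag{5.1}$$

By Lemma 4.2, there is a $K_0$ such that $\mathbb P\{R_x>K_0\}\le c_0/2$ for all $N$ and $x\in\Lambda_N$. Set $K=K_0+L_0+1$ and $\delta=c_0/4$.

For $x\in\Lambda_N$, $z\in\mathbb R$, and $\theta\in\mathbb R^d$, define

$$G(x,z,\theta)=\bigl\{\varphi:\ |\varphi_y-z-\theta\cdot(y-x)|\le K\langle y-x\rangle^\xi\ \text{ for all }y\in\Lambda_{2N}\bigr\}$$

and

$$I_x(z;\theta,a)=\mathbf 1\bigl\{|z-a-\theta\cdot x|\le KN^\xi\ \text{ and }\ \mu^{\theta,a}(G(x,z,\theta))\ge\delta\bigr\}.$$

The indicator $I_x$ is a function of the environment. It says that the boundary condition $(\theta,a)$ holds a fraction $\delta$ of the interface's mass near the point $(x,z)$. The total weight of the boundary conditions that do this at height zero is

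$$Y_x=\int\nu(d\theta)\int_{\mathbb R}I_x(0;\theta,a)\,da .$$

**Lemma 5.3.** *For all large $N$, $\ \sum_{x\in\Lambda_N}\mathbb E[Y_x]\ge2\delta|\Lambda_N|$.*

*Proof.* By Lemma 3.1, $I_x(0;\theta,a)$ has the same law as $I_x(-a-\theta\cdot x;0,0)$. Hence

$$\mathbb E[Y_x]=\mathbb E\int_{\mathbb R}I_x(z;0,0)\,dz. \tag{5.2}$$

Let $q_x(z)=\mu\{|\psi_x-z|\le L_0,\ R_x\le K_0\}$. Since $\psi$ and $\psi'$ are independent given $M$,

$$\mathbb E\Bigl[\sup_z q_x(z)\Bigr]\ge\mathbb E[q_x(\psi_x')]\ge\mathbb P\{|\psi_x-\psi_x'|\le L_0\}-c_0/2 .$$

By Assumption 5.1, the average of the left-hand side over $x\in\Lambda_N$ is at least $2\delta$. Since $q_x\le1$, the average of $\mathbb P\{\sup_zq_x(z)>\delta\}$ is at least $\delta$.

Suppose $q_x(z_0)>\delta$ and $|z-z_0|\le1$. Every $\psi$ in the event defining $q_x(z_0)$ satisfies

$$|\psi_y-z|\le K_0\langle y-x\rangle^\xi+L_0+1\quad\text{for all }y\in\Lambda_{2N}.$$

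That event is non-empty, so also $|z|\le K_0N^\xi+L_0+1$. Thus $I_x(z;0,0)=1$. The integral in (5.2) is therefore at least $2$ whenever $\sup_zq_x(z)>\delta$. ∎

The second moment is controlled by a deterministic fact: interfaces with different tilts can be close only along a thin set. The computation parallels Córdoba's $L^2$ argument for the Kakeya problem [10].

**Lemma 5.4.** *Let $\theta,\theta'\in\Theta$ with $\varepsilon=|\theta-\theta'|>0$, and set $\ell=\varepsilon^{-1/(1-\xi)}$. For all $\varphi,\varphi'\in\mathbb R^{\mathbb Z^d}$,*

$$\sum_{x\in\Lambda_N}\int_{\mathbb R}\mathbf 1\{\varphi\in G(x,z,\theta),\ \varphi'\in G(x,z,\theta')\}\,dz\le CN^{d-1}\min(N,\ell).$$

*Proof.* For each $x$ the integrand vanishes unless $|z-\varphi_x|\le K$, so each integral is at most $2K$. Let $\mathcal M$ be the set of $x\in\Lambda_N$ for which the integrand is non-zero for some $z$.

Take $x,y\in\mathcal M$. Since $y\in\mathcal M$, we have $|\varphi_y-\varphi_y'|\le2K$. Since $x\in\mathcal M$, there is a $z$ for which both $|\varphi_y-z-\theta\cdot(y-x)|$ and $|\varphi_y'-z-\theta'\cdot(y-x)|$ are at most $K\langle y-x\rangle^\xi$. Therefore

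$$|(\theta-\theta')\cdot(y-x)|\le4K\langle y-x\rangle^\xi .$$

Choose a coordinate $i$ with $|\theta_i-\theta_i'|=\varepsilon$. If $y-x=te_i$ with $t\ge1$, then $\varepsilon t\le8Kt^\xi$, so $t\le C\ell$. Because $\Theta$ is bounded, $\ell$ is bounded below. Each line parallel to $e_i$ thus contains at most $C\min(N,\ell)$ points of $\mathcal M$. There are $(2N+1)^{d-1}$ such lines through $\Lambda_N$. ∎

**Lemma 5.5.** *For all $N$, $\ \sum_{x\in\Lambda_N}\mathbb E[Y_x^2]\le C|\Lambda_N|$.*

*Proof.* Apply Lemma 3.1 with a constant shift to both factors at once:

$$\mathbb E[I_x(0;\theta,a)\,I_x(0;\theta',a')]=\mathbb E[I_x(-a;\theta,0)\,I_x(-a;\theta',a'-a)].$$

Substituting $z=-a$ and $b=a'-a$ gives

$$\sum_{x\in\Lambda_N}\mathbb E[Y_x^2]=\iint\nu(d\theta)\nu(d\theta')\int_{\mathbb R}db\ \mathbb E\sum_{x\in\Lambda_N}\int_{\mathbb R}I_x(z;\theta,0)\,I_x(z;\theta',b)\,dz. \tag{5.3}$$

By (5.1), we may assume $\theta\ne\theta'$. Define $\varepsilon$ and $\ell$ as in Lemma 5.4.

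The first condition in the definition of $I_x$ shows that the integrand in (5.3) vanishes unless

$$|b|\le2KN^\xi+d\varepsilon N .$$

The second condition gives

$$I_x(z;\theta,0)\,I_x(z;\theta',b)\le\delta^{-2}\,\mu^{\theta,0}(G(x,z,\theta))\,\mu^{\theta',b}(G(x,z,\theta')).$$

Now integrate the bound of Lemma 5.4 against $\mu^{\theta,0}(d\varphi)\,\mu^{\theta',b}(d\varphi')$. It follows that the $db$ integral in (5.3) is at most

$$CN^{d-1}\min(N,\ell)\,(N^\xi+\varepsilon N).$$

We have $\min(N,\ell)\le N^{1-\xi}\ell^\xi$ and $\varepsilon\ell=\ell^\xi=\varepsilon^{-\kappa}$. The last display is therefore at most $CN^d\varepsilon^{-\kappa}$, and (5.1) finishes the proof. ∎

*Proof of Theorem 5.2.* Lemmas 5.3 and 5.5 and the Cauchy–Schwarz inequality give, for all large $N$,

$$\frac1{|\Lambda_N|}\sum_{x\in\Lambda_N}\mathbb P\{Y_x>0\}\ge\frac{\bigl(\sum_x\mathbb E[Y_x]\bigr)^2}{|\Lambda_N|\sum_x\mathbb E[Y_x^2]}\ge c .$$

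Choose a deterministic $x_N\in\Lambda_N$ with $\mathbb P\{Y_{x_N}>0\}\ge c$, and translate the lattice so that $x_N$ becomes the origin. Since $x_N+\Lambda_N\subset\Lambda_{2N}$, we obtain an event $E_N$ with $\mathbb P(E_N)\ge c$ on which the following holds: there are a $\theta\in\Theta$ and a finite-volume measure, in a box containing $\Lambda_N$, that gives mass at least $\delta$ to

$$\{|\varphi_y-\theta\cdot y|\le K\langle y\rangle^\xi\text{ for all }y\in\Lambda_N\}.$$

With probability at least $c$, infinitely many $E_N$ occur. In that case $\mathcal T_\xi\cap\Theta\ne\varnothing$ by Lemma 3.2.

Each set $\Omega_{\theta,\xi}$ is invariant under translations of $\mathbb Z^d$. Hence $\mathcal T_\xi$ is unchanged when the environment is translated along $\mathbb Z^d$. By ergodicity, $\mathbb P\{\mathcal T_\xi\cap\Theta\ne\varnothing\}=1$. ∎

*Proof of Theorem 2.1.* Part (a) follows from Theorems 5.2, A.1, and B.1.

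For (b) we use the standard codimension argument. Fix a closed dyadic cube $Q\subset\mathbb R^d$ and $0<\eta<d-\kappa$. Let $\Gamma\subset Q$ be the limit set of dyadic fractal percolation with retention probability $2^{-\eta}$, independent of $M$. This compact set has two properties [21, Chapter 9]:

- It has dimension $d-\eta>\kappa$ with positive probability.
- It almost surely misses any fixed set of dimension less than $\eta$.

By (a) and Fubini's theorem, for almost every $M$ the set $\Gamma$ meets $\mathcal T_\xi$ with positive probability. Hence $\dim(\mathcal T_\xi\cap Q)\ge\eta$. Let $Q$ range over all dyadic cubes and let $\eta\uparrow d-\kappa$ along a sequence.

For (c), note that $\alpha_d<d/(d+1)$ for all $d\ge2$. So (b) applies for some $\xi$, and $\mathcal T_\xi$ is uncountable. Every Gibbs measure is a mixture of extreme ones [14, Theorem 7.26]. Thus for each $\theta\in\mathcal T_\xi$ some extreme Gibbs measure is concentrated on $\Omega_{\theta,\xi}$. These sets are disjoint for distinct $\theta$. ∎

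## Appendix A. Verifying Assumption 4.1 for i.i.d. weights

**Theorem A.1.** *Under (2.1), the environment (2.2) satisfies Assumption 4.1 with $\alpha=\alpha_d$.*

We follow the strategy used at zero temperature in [11], which combines a local shear with concentration of the energy. The concentration step is the martingale argument familiar from directed polymers [9].

Let $F(M)=\log Z_V^0$. The variable $e^F$ has finite mean. Restricting every height to its cell of index $0$ gives $F\ge\beta\sum_{x\in V}\omega_{x,0}-C|V|$. Hence $F$ has all moments.

**Lemma A.2.** *For each $p\ge2$ there is a $C$ such that, for every deterministic $s$ supported in a set $A\subset V$,*

$$\|F(T_sM)-F(M)\|_p\le C|A|^{1/2}.$$

*Proof.* Fix $x\in V$, and let $\bar\psi$ be the average of $\psi$ over the $2d$ neighbors of $x$. The edges at $x$ contribute $d(\psi_x-\bar\psi)^2$ to $\frac12\mathcal D(\psi)$, plus terms that do not involve $\psi_x$. Consequently

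$$F=F_x'+D_x,\qquad D_x=\log\int z_x(a)\,\pi_x(da),\qquad z_x(a)=\int e^{-\beta d(t-a)^2}M_x(dt), \tag{A.1}$$

where the number $F'_x$ and the probability measure $\pi_x$ depend only on $(M_y)_{y\ne x}$.

By (2.3), the law of $z_x(a)$ does not depend on $a$. Also $\mathbb E[z_x(0)]<\infty$ and $\log z_x(0)\ge\beta\omega_{x,0}-4\beta d$, so $\log z_x(0)$ has all moments. We now have

$$\mathbb E[e^{D_x}]=\mathbb E[z_x(0)]\qquad\text{and}\qquad D_x\ge\int\log z_x(a)\,\pi_x(da),$$

the latter by Jensen's inequality. The first relation bounds the moments of $D_x^+$ and the second bounds those of $D_x^-$. Thus $\|D_x\|_p\le C$, uniformly in $x$ and $N$.

Let $\mathcal F$ be the $\sigma$-algebra generated by $(M_y)_{y\notin A}$. Starting from $\mathcal F$, reveal the measures $M_x$, $x\in A$, one at a time. By (A.1), the martingale increment of $F$ at $x$ equals that of $D_x$, so its $L^p$ norm is at most $C$. The Burkholder and Minkowski inequalities give

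$$\|F-\mathbb E[F\mid\mathcal F]\|_p\le C|A|^{1/2}. \tag{A.2}$$

The environments $M$ and $T_sM$ agree off $A$ and have the same conditional law given $\mathcal F$. So (A.2) holds for $F(T_sM)$ with the same centering, and the lemma follows. ∎

**Lemma A.3.** *For each $p\ge1$ there is a $C$ such that, for every deterministic $s$ supported in a set $A\subset V$,*

$$\|\mathcal D(s,\psi)\|_p\le C\,\mathcal D(s)^{1/2}|A|^{1/4}.$$

*Proof.* By homogeneity we may assume $\mathcal D(s)=1$. A change of variables in the partition function gives, for $t>0$,

$$\mu\bigl(e^{\beta t\mathcal D(s,\psi)}\bigr)=\exp\bigl\{\beta t^2/2+F(T_{ts}M)-F(M)\bigr\}. \tag{A.3}$$

Markov's inequality then yields

$$\mu\{\mathcal D(s,\psi)\ge t\}\le\exp\{-\beta t^2/2+F(T_{ts}M)-F(M)\}.$$

Split according to whether $F(T_{ts}M)-F(M)\le\beta t^2/4$, and apply Lemma A.2 with exponent $p+1$:

$$\mathbb P\{\mathcal D(s,\psi)\ge t\}\le e^{-\beta t^2/4}+C\bigl(|A|^{1/4}/t\bigr)^{2p+2}.$$

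The same bound holds with $-s$ in place of $s$. Integrating the tails proves the lemma. ∎

**Lemma A.4.** *Let $\rho\ge1$ be an integer and $B=B(x,\rho)\subset\Lambda_{10N}$. Suppose $f$ is supported in $B$, with $\sum_yf_y=0$ and $|f|\le\rho^{-d}$. Then for each $p\ge1$,*

$$\Bigl\|\sum_yf_y\psi_y\Bigr\|_p\le C\rho^{1-d/4}.$$

*Proof.* Let $v$ vanish off $V$ and solve $Lv=f$ in $V$. Then $\sum_yf_y\psi_y=\mathcal D(v,\psi)$. We first show that

$$|v_y|\le C\rho\,(\rho+|y-x|)^{1-d}. \tag{A.4}$$

Since $f$ has zero sum,

$$f=|B|^{-1}\sum_{w,w'\in B}f_w(\delta_w-\delta_{w'}).$$

Join each $w$ to $w'$ by the path that corrects the coordinates one after another. Each edge is used by at most $C\rho^{d+1}$ pairs. Hence $f$ is a linear combination of the dipoles $\delta_w-\delta_{w'}$ along the edges of $B$, with coefficients at most $C\rho^{1-d}$ in absolute value.

The fundamental solution $g$ of $L$ on $\mathbb Z^d$ satisfies $|g_y-g_{y'}|\le C\langle y\rangle^{1-d}$ for $y\sim y'$ [19, Chapter 4]. Therefore $u=g*f$ obeys

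$$|u_y|\le C\rho^{1-d}\sum_{w\in B}\langle y-w\rangle^{1-d}\le C\rho\,(\rho+|y-x|)^{1-d}.$$

The difference $u-v$ is harmonic in $V$ and is at most $C\rho N^{1-d}$ in absolute value on $\partial V$. Since $\rho+|y-x|\le CN$ on $V$, the maximum principle gives (A.4).

Next we split $v$ into dyadic pieces. Put $\rho_j=2^j\rho$ and

$$\zeta_j(y)=\min\bigl(1,(2-|y-x|/\rho_j)^+\bigr),\qquad\chi_0=\zeta_0,\qquad\chi_j=\zeta_j-\zeta_{j-1}\quad(j\ge1).$$

The functions $\chi_j$ sum to one. Each is $C/\rho_j$-Lipschitz and supported in $B(x,2\rho_j)$. For $j\ge1$, $\chi_j$ vanishes on $B(x,\rho_{j-1})$, which contains $B$. Summation by parts gives

$$\mathcal D(\chi_jv)=\sum_y\chi_j(y)^2v_yf_y+\sum_{y\sim y'}(\chi_j(y)-\chi_j(y'))^2v_yv_{y'}.$$

The first sum vanishes for $j\ge1$ and is at most $C\rho^{2-d}$ for $j=0$. By (A.4), the second sum is at most $C\rho_j^{d-2}\rho^2\rho_j^{2-2d}$. Thus $\mathcal D(\chi_jv)\le C\rho^2\rho_j^{-d}$ for all $j$, and Lemma A.3 gives

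$$\|\mathcal D(v,\psi)\|_p\le C\sum_{j\ge0}\rho\,\rho_j^{-d/2}\rho_j^{d/4}\le C\rho^{1-d/4}. \qquad ∎$$

*Proof of Theorem A.1.* Fix $\xi>\alpha_d$. For $x\in\Lambda_{2N}$, let $A_j(x)$ be the average of $\psi$ over $B(x,2^j)$, and set $A_{-1}(x)=\psi_x$. If $2^J\le4N$, then Lemma A.4 gives

$$\|\psi_x-A_J(x)\|_p\le\sum_{j=0}^J\|A_{j-1}(x)-A_j(x)\|_p\le C\sum_{j=0}^J2^{j(1-d/4)}\le C2^{J\xi}. \tag{A.5}$$

For distinct $x,y\in\Lambda_{2N}$, choose $J$ with $2^J\le|x-y|<2^{J+1}$. Lemma A.4 in the cube $B(x,2|x-y|)$ gives $\|A_J(x)-A_J(y)\|_p\le C2^{J\xi}$. Together with (A.5) at $x$ and at $y$, this proves the first bound in Assumption 4.1.

For the second bound, choose $J$ with $2^J\le N<2^{J+1}$, and let $f$ be the uniform probability mass function on $B(x,2^J)$. Let $v$ vanish off $V$ and solve $Lv=f$ in $V$. Simple random walk leaves $V$ in expected time at most $CN^2$, so $0\le v\le CN^{2-d}$. Hence

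$$\mathcal D(v)=\sum_yf_yv_y\le CN^{2-d}.$$

Lemma A.3 gives $\|A_J(x)\|_p=\|\mathcal D(v,\psi)\|_p\le CN^{1-d/4}$, and (A.5) completes the proof. ∎

## Appendix B. Verifying Assumption 5.1 for i.i.d. weights

**Theorem B.1.** *Let $d\ge2$. Under (2.1), the environment (2.2) satisfies Assumption 5.1.*

The link between replica overlap and the bias of the weights seen by a path is due to Carmona and Hu [8] and to Comets, Shiga, and Yoshida [9]. Testing that bias in a coarse-grained tube is also familiar from the polymer literature [15].

The idea is as follows. If the two replicas were far apart, the weights in a tube around the interface would be noticeably larger than average. There are too few tubes for this to be possible.

Choose $w$ with $0<\mathbb P\{\omega_{0,0}>w\}<1$, and define the centered function

$$h(t)=\mathbf 1\{t>w\}-\mathbb P\{\omega_{0,0}>w\}.$$

**Lemma B.2.** *There are $c_1,C_1\in(0,\infty)$ such that, for every $r>0$, the variable $P=re^{\beta\omega}/(1+re^{\beta\omega})$, with $\omega=\omega_{0,0}$, satisfies*

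$$c_1\mathbb E[P]-C_1\mathbb E[P^2]\le\mathbb E[h(\omega)P]\le\mathbb E[P].$$

*Proof.* The upper bound holds because $h\le1$. For the lower bound, write $P=P(\omega)$ and note that

$$\mathbb E[h(\omega)P]=\mathbb E[h(\omega)(P(\omega)-P(w))],$$

where the integrand on the right is non-negative.

If $r\le1$ and $\omega>w$, then

$$P(\omega)-P(w)\ge r\,\frac{e^{\beta\omega}-e^{\beta w}}{(1+e^{\beta\omega})(1+e^{\beta w})}.$$

So $\mathbb E[hP]\ge cr\ge c_1\mathbb E[P]$, where we used $\mathbb E[P]\le r\,\mathbb E[e^{\beta\omega}]$.

If $r>1$, then $\mathbb E[P^2]$ is bounded below by a positive constant. For large $C_1$ the claimed lower bound is then non-positive. ∎

*Proof of Theorem B.1.* Fix an integer $\ell\ge6$ and take $N\ge\ell$. In this proof, constants do not depend on $\ell$.

For $x\in\Lambda_N$, let $\hat x\in\ell\mathbb Z^d\cap\Lambda_{2N}$ be obtained by rounding each coordinate of $x$ down to a multiple of $\ell$. Let $k_x(t)=\lfloor t-U_x\rfloor$ be the index of the cell at $x$ that contains $t$. Define the coarse interface

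$$\mathbf c=(\lfloor\psi_y\rfloor)_{y\in\ell\mathbb Z^d\cap\Lambda_{2N}}.$$

For an integer array $\mathbf b$ with the same index set, let

$$S(\mathbf b)=\sum_{x\in\Lambda_N}\ \sum_{k:\,|k-\mathbf b_{\hat x}|\le\ell}h(\omega_{x,k}).$$

We bound $\mathbb E[S(\mathbf c)]$ from above and from below.

*Upper bound.* For fixed $\mathbf b$, the sum $S(\mathbf b)$ has $n=(2\ell+1)|\Lambda_N|$ independent centered terms, each with range of length one. Hoeffding's lemma gives $\mathbb E[e^{tS(\mathbf b)}]\le e^{t^2n/8}$.

Let $\pi(\mathbf b)=\mathbb P\{\mathbf c=\mathbf b\}$, and let $H$ be the Shannon entropy of $\pi$. By Jensen's inequality, for $t>0$,

$$t\,\mathbb E[S(\mathbf c)]-H\le\log\mathbb E\bigl[e^{tS(\mathbf c)}\pi(\mathbf c)\bigr]\le\log\sum_{\mathbf b}\pi(\mathbf b)\,\mathbb E[e^{tS(\mathbf b)}]\le t^2n/8 .$$

Optimizing over $t$ gives $\mathbb E[S(\mathbf c)]\le\sqrt{nH/2}$.

An integer-valued variable $X$ has entropy at most $\log(1+\mathbb E|X|)+C$. The array $\mathbf c$ is determined by $\mathbf c_0$ and its increments along a spanning tree of the grid. By Theorem A.1, $\mathbb E|\mathbf c_0|\le CN$, and each increment has mean absolute value at most $C\ell$. Subadditivity of entropy gives $H\le C\log N+C(N/\ell)^d\log\ell$. Therefore

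$$\limsup_{N\to\infty}\frac{\mathbb E[S(\mathbf c)]}{|\Lambda_N|}\le C\sqrt{\ell^{1-d}\log\ell}. \tag{B.1}$$

*Lower bound.* Fix $x\in\Lambda_N$ and $k\in\mathbb Z$, and define

$$\mathcal E_k=\{|k-\mathbf c_{\hat x}|\le\ell\},\qquad\mathcal A_k=\{k_x(\psi_x)=k\},\qquad P_k=\mu(\mathcal A_k).$$

The weight $\omega_{x,k}$ enters $\mu$ only through the factor $e^{\beta\omega_{x,k}}$ on $\mathcal A_k$. Thus $P_k$ has the form in Lemma B.2, with an $r$ that does not depend on $\omega_{x,k}$. For the same reason,

$$u=\mu(\mathcal E_k\mid\mathcal A_k)\qquad\text{and}\qquad v=\mu(\mathcal E_k\mid\mathcal A_k^c)$$

do not depend on $\omega_{x,k}$.

Let $\mathbb E'$ denote integration over $\omega_{x,k}$ alone. Since $\mu(\mathcal E_k)=v+(u-v)P_k$ and $h$ is centered, Lemma B.2 gives

$$\mathbb E'[h(\omega_{x,k})\mu(\mathcal E_k)]=(u-v)\,\mathbb E'[h(\omega_{x,k})P_k]\ge\mathbb E'\bigl[c_1uP_k-C_1P_k^2-vP_k\bigr].$$

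Here $uP_k=\mu(\mathcal E_k\cap\mathcal A_k)$, and

$$vP_k=v(1-P_k)P_k+vP_k^2\le\mu(\mathcal E_k)P_k+P_k^2 .$$

Take expectations and sum over $k$. All the sums converge absolutely because $\sum_k\mu(\mathcal E_k)=2\ell+1$ and $\sum_kP_k=1$. With

$$\mathcal B_x=\{|k_x(\psi_x)-\mathbf c_{\hat x}|\le\ell\},\qquad\mathcal B_x'=\{|k_x(\psi_x')-\mathbf c_{\hat x}|\le\ell\},$$

we find that the contribution of the site $x$ to $\mathbb E[S(\mathbf c)]$ is at least

$$c_1\mathbb P(\mathcal B_x)-\mathbb P(\mathcal B_x')-(C_1+1)\,\mathbb P\{k_x(\psi_x)=k_x(\psi_x')\}.$$

Theorem A.1 with $\xi=3/4$ and Markov's inequality give

$$\mathbb P(\mathcal B_x^c)\le\mathbb P\{|\psi_x-\psi_{\hat x}|>\ell-3\}\le C\ell^{-1/4}.$$

Each of the events $\mathcal B_x\cap\mathcal B_x'$ and $\{k_x(\psi_x)=k_x(\psi_x')\}$ implies $|\psi_x-\psi_x'|\le2\ell+1$. Hence

$$\frac{\mathbb E[S(\mathbf c)]}{|\Lambda_N|}\ge c_1-C\ell^{-1/4}-\frac{C_1+2}{|\Lambda_N|}\sum_{x\in\Lambda_N}\mathbb P\{|\psi_x-\psi_x'|\le2\ell+1\}. \tag{B.2}$$

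Since $d\ge2$, we can fix $\ell$ so large that $C\ell^{-1/4}$ and the right-hand side of (B.1) are both less than $c_1/4$. Comparing (B.1) with (B.2) gives Assumption 5.1 with $L_0=2\ell+1$ and $c_0=c_1/(2C_1+4)$. ∎
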